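\documentclass[11pt]{article}

\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\oM}{\overline M}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname*{ess\,osc}}
\newcommand{\Reg}{\operatorname{Reg}}

\title{\textbf{The Sharp H\"older Threshold for Partial Regularity\\ of Minimizing Constraint Maps}}
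\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K\subset\R^m$ be a compact obstacle whose boundary is locally the graph of a $C^{0,\beta}$ function. We prove that if $\beta>2/3$, then a map of $n$ variables that minimizes the Dirichlet energy among maps avoiding $\operatorname{int}K$ is continuous outside a closed set of dimension at most $n-3$. The modulus of continuity is of H\"older type for Lipschitz obstacles. For $\beta<1$ it is a power of the logarithm, and we find the optimal power. At $\beta=2/3$, small-energy regularity fails in every dimension $n\ge3$, and for $n\ge7$ we construct a global minimizer that is discontinuous at every point.
\end{abstract}

\section{Introduction and main results}

Fix an open set $\Omega\subset\R^n$, $n\ge2$. An \emph{obstacle} is the closure $K$ of a bounded domain in $\R^m$, $m\ge2$, and we write
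\[
 M:=\R^m\setminus K,\qquad \oM=\R^m\setminus\operatorname{int}K .
\]
For $0<\beta\le1$, we say that $\partial K$ is of class $C^{0,\beta}$ if each of its points has a neighborhood in which, in suitable Euclidean coordinates,
\begin{equation}\label{eq:graph}
 \oM=\{(z,s):s\ge g(z)\},\qquad |g(z)-g(z')|\le L|z-z'|^\beta .
\end{equation}

\begin{definition}
Let $\cN\subset\R^m$ be closed. We call $u\in W^{1,2}_{\rm loc}(\Omega;\cN)$ a \emph{local minimizer} if
\[
 \int_B|Du|^2\le\int_B|Dv|^2
\]
whenever $B\Subset\Omega$ is a ball and $v\in W^{1,2}(B;\cN)$ has the same trace as $u$. When $\cN=\oM$, we call $u$ a \emph{local minimizing constraint map}.
\end{definition}

Following \cite{Liu}, we denote the continuity set and the singular set by
\[
 \Reg_0(u):=\Bigl\{x\in\Omega:\lim_{r\downarrow0}\osc_{B_r(x)}u=0\Bigr\},
 \qquad \Sigma(u):=\Omega\setminus\Reg_0(u).
\]
Variations of the domain are admissible for every target. Hence the normalized energy $\Theta(a,r)=\Theta_u(a,r):=r^{2-n}\int_{B_r(a)}|Du|^2$ of a local minimizer satisfies the monotonicity formula \cite[Section~2.4]{Simon}
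\begin{equation}\label{eq:mono}
 \Theta(a,r)-\Theta(a,s)=2\int_{B_r(a)\setminus B_s(a)}|x-a|^{2-n}|\partial_ru|^2
 \qquad(0<s<r,\ B_r(a)\Subset\Omega).
\end{equation}

For a closed smooth target manifold, Schoen and Uhlenbeck \cite{SU} proved that $\Sigma(u)$ is closed and has dimension at most $n-3$. Duzaar \cite{Duzaar} and Duzaar--Fuchs \cite{DF} obtained the same result for smooth obstacles. Luckhaus \cite{Luckhaus} gave a proof that only needs an asymptotically nonexpansive nearest-point projection. Criticality alone is not enough: Rivi\`ere \cite{Riviere} found weakly harmonic maps into $\mathbb S^2$ that are discontinuous everywhere.

Results for nonsmooth targets use additional structure, such as nonpositive curvature \cite{GS,KS} or piecewise regularity, as in Wang's work on a class of Lipschitz manifolds \cite{Wang}. Special geometry can also remove the singularities altogether; see Fuchs--Wiegner \cite{FW} for smooth graph obstacles.

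The recent theory of constraint maps \cite{FKS,FGKS,Survey} builds on the partial regularity theorem. Figalli, Guerra, Kim, and Shahgholian asked how smooth the obstacle must be for minimizers to be $C^{1,1}$ on $\Reg_0(u)$ \cite[Problem~7.1]{Survey}. Liu \cite{Liu} showed that the threshold in the H\"older scale is $\partial K\in C^{1,1}$. We address the question that precedes this one: how smooth must the obstacle be for $\Reg_0(u)$ to be large, or even nonempty?

The threshold lies below the Lipschitz class, in a range where $\oM$ need not be a Lipschitz neighborhood retract. Throughout the paper,
\[
 \gamma:=2-\frac1\beta,\qquad \kappa:=\frac{3\beta-2}{2-2\beta}=\frac{\gamma-1/2}{1-\gamma}\quad(\text{for }\beta<1).
\]

\begin{theorem}\label{thm:main}
Let $\partial K$ be of class $C^{0,\beta}$ with $2/3<\beta\le1$. There are positive constants $\eps_0$, $\alpha$, $C$, depending only on $n$, $\beta$, and $K$, such that every local minimizing constraint map $u$ has the following properties.
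\begin{enumerate}[label=\textup{(\roman*)}]
\item If $B_{2r}(x_0)\Subset\Omega$ and $\Theta(x_0,2r)\le\eps_0$, then $u$ has a continuous representative on $B_r(x_0)$. For $x,y\in B_r(x_0)$ with $0<|x-y|\le r/4$, it satisfies
\[
 |u(x)-u(y)|\le
 \begin{cases}
 C\bigl(\log(r/|x-y|)\bigr)^{-\kappa},&\beta<1,\\
 C\bigl(|x-y|/r\bigr)^{\alpha},&\beta=1.
 \end{cases}
\]
\item The set $\Sigma(u)$ is relatively closed. It is empty if $n=2$, discrete if $n=3$, and of Hausdorff dimension at most $n-3$ if $n\ge4$.
\end{enumerate}
\end{theorem}

To our knowledge this is new already for general Lipschitz obstacles, a class that contains every convex body. The next theorem shows that part (i) is sharp in every dimension $n\ge3$. A \emph{global minimizer} is a map of least energy among all $\oM$-valued maps with its trace.

\begin{theorem}\label{thm:sharp}
Let $2/3\le\beta<1$. There is an obstacle $K\subset\R^6$ with $C^{0,\beta}$ boundary such that, for every $n\ge3$, some global minimizer $u\in W^{1,2}(B_1;\oM)$ satisfies
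\[
 \lim_{r\downarrow0}\Theta(0,r)=0,\qquad
 \liminf_{r\downarrow0}\,|\log r|^{\kappa}\osc_{B_r}u>0 .
\]
In particular, for $\beta=2/3$ the map is discontinuous at a point of zero energy density.
\end{theorem}

In higher dimensions, nothing remains of partial regularity at the endpoint.

\begin{theorem}\label{thm:nowhere}
There is an obstacle $K\subset\R^{24}$ with $C^{0,2/3}$ boundary such that, for every $n\ge7$, some bounded global minimizer $u\in W^{1,2}(B_1;\oM)$ has essential oscillation at least $2$ on every ball. In particular, $\Reg_0(u)=\emptyset$.
\end{theorem}

We do not know whether part (ii) of Theorem~\ref{thm:main} fails at $\beta=2/3$ when $3\le n\le6$.

The exponent arises as follows. Lifting a point of the epigraph \eqref{eq:graph} by $t$ leaves room to move it by a multiple of $t^{1/\beta}$ in any direction. This bounds $\Delta u$, in a weak norm, by the $\gamma$-th power of its vertical component, which in turn is controlled by the right side of \eqref{eq:mono}. The outcome is an inequality
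\[
 \Theta(a,r)-\Theta(a,\lambda r)\ge c\,\Theta(a,r)^{1/\gamma}.
\]
It plays the role of the \L ojasiewicz inequality in Simon's work \cite{Simon83}. It forces the averages of $u$ to converge when $\gamma>1/2$, that is, when $\beta>2/3$. The main difficulty in deriving it is that the energy could concentrate on a small set, where a weak bound on $\Delta u$ does not detect it.

Four propositions lead to Theorem~\ref{thm:main}. Section~\ref{sec:geometry} records the admissible motions of the target and proves compactness of minimizers. Section~\ref{sec:reverse} proves, for an arbitrary closed target, a reverse H\"older inequality with an area term. Section~\ref{sec:area} bounds that term by the total variation of the Laplacian. These two estimates exclude concentration, and Section~\ref{sec:loj} deduces the \L ojasiewicz inequality. The examples are constructed in Sections~\ref{sec:sharp} and~\ref{sec:nowhere}.

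\section{\texorpdfstring{$C^{0,\beta}$}{H\"older} target geometry}\label{sec:geometry}

In place of a retraction we use a deformation that pushes $\oM$ into its interior. Such deformations are a standard tool for domains with continuous boundary; compare \cite{BZ}. With this replacement, the compactness proof is that of Luckhaus \cite{Luckhaus}.

\begin{proposition}\label{prop:geometry}
Let $\partial K$ be of class $C^{0,\beta}$, $0<\beta\le1$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item There are $t_0,c_0\in(0,1]$, unit vectors $e_1,\dots,e_N$, and smooth Lipschitz functions $\chi_i:\R^m\to[0,1]$ with $\sum_i\chi_i^2=1$, such that
\begin{equation}\label{eq:cusp}
 y+te_i+\xi\in\oM\quad\text{if}\quad y\in\oM,\ \ \chi_i(y)>0,\ \ 0\le t\le t_0,\ \ |\xi|\le c_0t^{1/\beta}.
\end{equation}
\item Local minimizing constraint maps are locally bounded.
\item If local minimizing constraint maps $u_j$ converge weakly to $u$ in $W^{1,2}_{\rm loc}(\Omega)$, then the convergence is strong and $u$ is a local minimizing constraint map.
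\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: admissible motions.}
In the chart \eqref{eq:graph}, take the vertical unit vector, and let $c_0\le1/2$ and $Lc_0^\beta\le1/2$. The motion in \eqref{eq:cusp} then increases $s$ by at least $t/2$ and $g(z)$ by at most $t/2$. Near a point outside $\partial K$, and outside a large ball, any direction works for small $t$. A partition of unity subordinate to a finite cover gives (i).

\medskip\noindent\emph{Step 2: local boundedness.}
Let $K\subset B_R$ and $F(y):=\frac12(|y|-R)_+^2$. For $0\le\psi\in C_c^\infty(\Omega)$ with small support and small $t>0$, the map $u-t\psi\nabla F(u)$ is admissible. Hence $\int Du:D(\psi\nabla F(u))\le0$. Since $F$ is convex, it follows that $\int D(F\circ u)\cdot D\psi\le0$. Thus $F\circ u\in W^{1,1}_{\rm loc}$ is subharmonic, which proves (ii).

\medskip\noindent\emph{Step 3: compactness.}
For $0\le t\le t_0$, let $\Phi_t$ be the composition of the maps $y\mapsto y+t\chi_i(y)e_i$, $1\le i\le N$. Then $\Phi_0=\mathrm{id}$, $|\partial_t\Phi_t|\le C$, and $\operatorname{Lip}\Phi_t\le1+Ct$. Let $t>0$. By \eqref{eq:cusp}, each factor either fixes a given point of $\oM$ or sends it into $M$, and no point is fixed by all factors. Therefore $\Phi_t(\oM)\subset M$. The compact set $\Phi_t^{-1}(K)$ thus has positive distance from $\oM$, so $\Phi_t$ maps a uniform neighborhood of $\oM$ into $M$.

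Take concentric balls $B\Subset B'\Subset\Omega$ and a map $v\in W^{1,2}(B';\oM)$ equal to $u$ outside $B$. By Fatou's lemma there are an intermediate ball $B_\rho$ and a subsequence along which the traces of $u_j$ are bounded in $W^{1,2}(\partial B_\rho)$ and converge in $L^2$ to the trace of $u$. Fix $0<\lambda<1/2$. The Luckhaus lemma, which holds for any target set \cite[Section~2.6]{Simon}, gives maps $w_j$ on $B_\rho\setminus B_{(1-\lambda)\rho}$ with traces $u_j$ and $u(\cdot/(1-\lambda))$ such that
\[
 \limsup_j\int|Dw_j|^2\le C\lambda,\qquad \|\dist(w_j,\oM)\|_{L^\infty}\to0 .
\]
Extend $w_j$ by $v(\cdot/(1-\lambda))$ inside the shell and by $u_j$ outside it. Let $\psi\in C_c^\infty(B';[0,1])$ equal $1$ on $B_\rho$. For fixed $t>0$ and large $j$, the map $\Phi_{t\psi(x)}(w_j(x))$ is a competitor for $u_j$ in $B'$, and its gradient is at most $(1+Ct)|Dw_j|+Ct|D\psi|$. Consequently
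\[
 \limsup_j\int_{B_\rho}|Du_j|^2\le\int_{B_\rho}|Dv|^2+C(\lambda+t),
\]
with $C$ independent of $\lambda$ and $t$. Let $\lambda,t\downarrow0$. Lower semicontinuity shows that $u$ is minimizing, and the choice $v=u$ gives strong convergence.
\end{proof}

\section{From minimality to a reverse H\"older inequality}\label{sec:reverse}

Set
\[
 J(Du):=\sum_{i<j}|\partial_iu\wedge\partial_ju|,
\]
where the wedge product is taken in $\R^m$. The competitor below uses only values already taken by $u$, so it needs no information about the target. It combines Morrey's almost conformal reparametrization \cite{Morrey} with homogeneous extension from the skeleton of a grid, as in \cite{SU,Luckhaus}.

\begin{proposition}\label{prop:reverse}
Let $u$ be a local minimizer with values in a closed set $\cN\subset\R^m$. If $B_r(a)\Subset\Omega$ and $0<\eps\le1/10$, then
\[
 \Theta\Bigl(a,\frac r{3\sqrt n}\Bigr)\le C_n\biggl[\eps\,\Theta(a,r)+r^{2-n}\int_{B_r(a)}J(Du)
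 +\eps^{-n-1}\Bigl(r^{1-n}\int_{B_r(a)}|Du|\Bigr)^2\biggr].
\]
\end{proposition}

\begin{proof}
\emph{Step 1: reparametrization of a disc.}
Let $\DD$ be the unit disc, and let $f\in W^{1,2}(\DD;\cN)$ have trace $g\in W^{1,2}(\partial\DD)$ of length $\ell$. We construct $\tilde f\in W^{1,2}(\DD;\cN)$ with trace $g$ and
\begin{equation}\label{eq:disc}
 \int_\DD|D\tilde f|^2\le C\Bigl(\int_\DD J(Df)+\eps\int_\DD|Df|^2+\eps\int_{\partial\DD}|g'|^2+\frac{\ell^2}\eps\Bigr),
\end{equation}
where $C$ is an absolute constant.

Write $g(e^{i\varphi})=c(\sigma(\varphi))$, where $\sigma(\varphi):=\int_0^\varphi|g'|$ and $c:\R\to\cN$ is $1$-Lipschitz and $\ell$-periodic (constant if $\ell=0$). Let $R\ge4$ be an absolute constant, fixed below. Extend $f$ to $1\le r\le R$ by
\[
 f(re^{i\varphi}):=c\Bigl((1-\lambda(r))\sigma(\varphi)+\lambda(r)\frac{\ell\varphi}{2\pi}\Bigr),
 \qquad\lambda(r):=\min\Bigl\{1,\frac{r-1}\eps,\frac{R-r}\eps\Bigr\}.
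\]
The extension equals $g$ on both boundary circles. Since $|\sigma(\varphi)-\ell\varphi/2\pi|\le\ell$, its energy is at most $C(\eps\int|g'|^2+\ell^2/\eps)$.

Put $G:=Df^{\mathsf T}Df+\eps^2|Df|^2I$ on $\DD\cap\{Df\ne0\}$, and $G:=I$ on the rest of $\CC$. This metric has bounded eccentricity. The measurable Riemann mapping theorem \cite[Chapter~5]{AIM} gives a quasiconformal map $\Psi:\CC\to\CC$ such that $D\Psi^{\mathsf T}D\Psi$ is a multiple of $G$ almost everywhere and $\Psi(z)=z+\sum_{k\ge1}b_kz^{-k}$ for $|z|>1$. By the area theorem, $|b_k|\le1$.

Let $\chi\in C_c^\infty(R\DD;[0,1])$ equal $1$ on $\frac R2\DD$, with $|D\chi|\le4/R$, and set $\tilde\Psi:=z+\chi(\Psi-z)$. For a sufficiently large absolute $R$ we have $|D\tilde\Psi-I|\le1/2$ on $\{|z|\ge R/2\}$. Thus $\tilde\Psi$ is quasiregular and equals the identity near infinity. By Stoilow factorization it is a quasiconformal homeomorphism, and its distortion outside $\DD$ is at most $3$.

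The map $f\circ\tilde\Psi^{-1}$ belongs to $W^{1,2}(R\DD;\cN)$ and has the same trace as $f$. Its energy on $\tilde\Psi(\DD)$ is
\[
 \int_\DD\tr(G^{-1}Df^{\mathsf T}Df)\sqrt{\det G}
 \le2\int_{\DD\cap\{Df\ne0\}}\sqrt{\det G}
 \le2\int_\DD\bigl(J(Df)+2\eps|Df|^2\bigr).
\]
Its remaining energy is at most three times that of the extension. Rescaling $R\DD$ to $\DD$ proves \eqref{eq:disc}. By a bi-Lipschitz change of variables, \eqref{eq:disc} also holds on the unit square.

\medskip\noindent\emph{Step 2: choice of a grid.}
Scale so that $a=0$ and $r=3\sqrt n$, and write $Q_s:=(-s,s)^n$. Let $E$, $A$, $L$ be the integrals over $Q_3$ of $|Du|^2$, $J(Du)$, $|Du|$. Consider translates of the cubical grid of mesh $\eps$, and let $S_k$ be the union of the $k$-faces contained in $Q_3$. For almost every translate, the restriction of $u$ to each face of positive dimension is an $\cN$-valued $W^{1,2}$ map, and these restrictions are compatible with traces and tangential derivatives. This follows from smooth approximation and Fubini's theorem; see \cite[Section~2.6]{Simon}. By averaging, we can choose the translate so that also
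\[
 \sum_{k=1}^{n}\eps^{n-k}\int_{S_k}|Du|^2\le CE,\qquad
 \eps^{n-2}\int_{S_2}J(Du)\le CA,\qquad
 \eps^{n-1}\int_{S_1}|Du|\le CL .
\]
There are at least $1/(2\eps)$ concentric grid cubes between $Q_1$ and $Q_2$, and their boundaries are disjoint. One of them, $Q$, therefore satisfies
\begin{equation}\label{eq:layer}
 \sum_{k=1}^{n-1}\eps^{n-k}\int_{S_k\cap\partial Q}|Du|^2\le C\eps E .
\end{equation}

\medskip\noindent\emph{Step 3: the competitor.}
Set $v:=u$ on $\partial Q$ and on the edges of the grid in $\overline Q$. On each $2$-face $F\subset\overline Q$ not contained in $\partial Q$, let $v$ be given by Step~1. If $\ell_F$ is the length of $u|_{\partial F}$, the sum of the energies on these faces, multiplied by $\eps^{n-2}$, is at most
\[
 C\eps^{n-2}\sum_F\Bigl(\int_FJ(Du)+\eps\int_F|Du|^2+\eps^2\int_{\partial F}|Du|^2+\frac{\ell_F^2}\eps\Bigr)
 \le C\bigl(A+\eps E+\eps^{-n-1}L^2\bigr).
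\]
Here we used $\sum\ell_F^2\le(\sum\ell_F)^2\le C\eps^{2-2n}L^2$.

For $k=3,\dots,n$ in turn, extend $v$ to each $k$-face of $\overline Q$ not contained in $\partial Q$ as a $0$-homogeneous map about its center. Because $k\ge3$, the energy on the face is at most $C\eps$ times the energy on its boundary. We obtain $v\in W^{1,2}(Q;\cN)$ with the trace of $u$. Minimality and \eqref{eq:layer} give
\[
 \int_{Q_1}|Du|^2\le\int_Q|Dv|^2\le C\bigl(A+\eps E+\eps^{-n-1}L^2\bigr).\qedhere
\]
\end{proof}

\section{The area estimate}\label{sec:area}

The energy of a map $w$ is not bounded by $\|w\|_{\rm BMO}\|\Delta w\|_{L^1}$, as truncations of $\log|x|$ in the plane show. We prove that this failure is confined to gradients that are nearly of rank one.

\begin{proposition}\label{prop:area}
Let $w\in W^{1,2}\cap{\rm BMO}(\R^n;\R^m)$, and assume that $\Delta w$ is a finite measure. For $0<\eps\le1$,
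\[
 \int_{\R^n}J(Dw)\le C_n\Bigl(\eps\int_{\R^n}|Dw|^2+\frac1\eps\,\|w\|_{\rm BMO}\,|\Delta w|(\R^n)\Bigr).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the Poisson representation.}
Let $p_t$ be the Poisson kernel of the upper half-space, and put
\[
 h_t:=p_t*\Delta w,\qquad N(t):=\|h_t\|_{L^1}.
\]
Since $h_t=p_{t-s}*h_s$ for $s<t$, the function $N$ is continuous, nonincreasing, and at most $|\Delta w|(\R^n)$. We have $\int\Delta p_t=0$ and $|\Delta p_t|\le Ct^{-2}p_t$. Summation over dyadic annuli therefore gives
\begin{equation}\label{eq:h-sup}
 |h_t(x)|\le\frac C{t^2}\int p_t(x-y)|w(y)-w_{B_t(x)}|\dd y\le\frac C{t^2}\|w\|_{\rm BMO}.
\end{equation}
From $\hat h_t=-|\xi|^2e^{-t|\xi|}\hat w$ we obtain
\begin{equation}\label{eq:plancherel}
 \int_0^\infty t\|h_t\|_{L^2}^2\dd t=\frac14\|Dw\|_{L^2}^2,\qquad Dw=-\int_0^\infty t\,Dh_t\dd t,
\end{equation}
where the last integral is improper and converges in $L^2$.

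For $s<t$ define
\[
 I(s,t):=\iint p_{t-s}(y-z)\,|h_s(y)\wedge h_t(z)|\dd y\dd z .
\]
Write $h_s=p_{3s/4}*h_{s/4}$ and $h_t=p_{t/2}*h_{t/2}$. The bounds $|Dp_t|\le Cp_t/t$ and $p_{3s/4+t/2}\le Cp_{t/2-s/4}$ give, for all $i,j$,
\[
 st\int|\partial_ih_s\wedge\partial_jh_t|\dd x\le C\,I(s/4,t/2).
\]
Inserting the representation \eqref{eq:plancherel} into $\partial_iw\wedge\partial_jw$, we conclude that
\begin{equation}\label{eq:J-I}
 \int J(Dw)\le C\iint_{0<s<t}I(s,t)\dd s\dd t .
\end{equation}

\medskip\noindent\emph{Step 2: a change of direction costs mass.}
For $a,b\in\R^m$ we have $|a\wedge b|^2\le2|a||b|(|a||b|-a\cdot b)$, and hence
\[
 |a\wedge b|\le\eps\,a\cdot b+\frac2\eps\bigl(|a||b|-a\cdot b\bigr).
\]
Apply this with $a=h_s(y)$ and $b=h_t(z)$, and integrate in $y$ first. Since $p_{t-s}*|h_s|\ge|h_t|$, the bound \eqref{eq:h-sup} yields
\begin{align*}
 I(s,t)&\le\eps\|h_t\|_{L^2}^2+\frac2\eps\int|h_t|\bigl(p_{t-s}*|h_s|-|h_t|\bigr)\\
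 &\le\eps\|h_t\|_{L^2}^2+\frac C\eps\|w\|_{\rm BMO}\frac{N(s)-N(t)}{t^2}.
\end{align*}
The first term contributes $\frac\eps4\|Dw\|_{L^2}^2$ to the double integral in \eqref{eq:J-I}. For the second,
\[
 \iint_{0<s<t}\frac{N(s)-N(t)}{t^2}\dd s\dd t
 =\int_0^\infty\Bigl(\int_0^r\dd s\int_r^\infty\frac{\mathrm dt}{t^2}\Bigr)\bigl(-\mathrm dN(r)\bigr)
 \le|\Delta w|(\R^n).\qedhere
\]
\end{proof}

\section{The \L ojasiewicz inequality}\label{sec:loj}

\begin{proposition}\label{prop:loj}
Under the hypotheses of Theorem~\ref{thm:main}, there are $\lambda,\eps_1,c\in(0,1/2)$, depending only on $n$, $\beta$, and $K$, such that
\begin{equation}\label{eq:loj}
 \Theta(a,r)-\Theta(a,\lambda r)\ge c\,\Theta(a,r)^{1/\gamma}
\end{equation}
whenever $B_r(a)\Subset\Omega$ and $\Theta(a,r)\le\eps_1$.
\end{proposition}

\begin{proof}
Scale so that $a=0$ and $r=2$, and set
\[
 E:=\int_{B_2}|Du|^2,\qquad E_{\rm rad}:=\int_{B_2\setminus B_1}|\partial_ru|^2,\qquad t:=E_{\rm rad}^{1/2}+E .
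\]
We may assume that $E>0$ and, by taking $\eps_1$ small, that $t\le t_0$. Define
\[
 \|\Delta u\|_*:=\sup\Bigl\{\int_{B_1}Du:D\zeta\ :\ \zeta\in W^{1,2}_0(B_1;\R^m),\ |\zeta|\le1,\ \|D\zeta\|_{L^2}\le1\Bigr\}.
\]

\noindent\emph{Step 1: a weak bound for the Laplacian.}
We claim that
\begin{equation}\label{eq:weak}
 \|\Delta u\|_*\le Ct^\gamma .
\end{equation}
Let $\zeta$ be as in the definition, and let $\psi\in C_c^\infty(B_2;[0,1])$ be radial and equal to $1$ on $B_1$. With the notation of Proposition~\ref{prop:geometry}, put
\[
 k_i:=\chi_i\circ u,\qquad \varphi_i:=t\psi k_ie_i-c_0t^{1/\beta}k_i^2\zeta .
\]
Since $k_i^2\le k_i^{1/\beta}$, the map $u+\varphi_i$ is admissible by \eqref{eq:cusp}. Moreover, $\|Dk_i\|_{L^2(B_2)}\le CE^{1/2}$ and $\|D\varphi_i\|_{L^2}\le Ct$. Minimality gives
\[
 c_0t^{1/\beta}\int Du:D(k_i^2\zeta)\le t\int Du:D(\psi k_ie_i)+Ct^2 .
\]
If $\bar k_i\in[0,1]$ is the mean of $k_i$ on $B_2$, Poincar\'e's inequality shows that
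\[
 \int Du:D(\psi k_ie_i)\le\bar k_i\int\partial_r\psi\;e_i\cdot\partial_ru+CE\le Ct .
\]
Summing over $i$ and using $\sum k_i^2=1$ proves \eqref{eq:weak}.

\medskip\noindent\emph{Step 2: decay when the Laplacian is small.}
The map $w:=(u-u_{B_2})/E^{1/2}$ is a local minimizer for a translated and dilated target. We find $\delta\in(0,1)$ and $\lambda\in(0,1/2)$, depending only on $n$ and $m$, such that
\begin{equation}\label{eq:half}
 \|\Delta w\|_*\le\delta\quad\Longrightarrow\quad\Theta_w(0,2\lambda)\le\tfrac12\Theta_w(0,2)=2^{1-n}.
\end{equation}
By \eqref{eq:mono},
\begin{equation}\label{eq:morrey}
 \Theta_w(x,\rho)\le1\qquad(x\in B_1,\ 0<\rho\le1).
\end{equation}
Write $w=H+z$ on $B_1$, where $H$ is harmonic and $z\in W^{1,2}_0$. Both have energy at most $1$. Given a matrix field $G$ with $|G|\le1$, the solution $\zeta\in W^{1,2}_0(B_1)$ of $\Delta\zeta=\dv G$ satisfies $\|\zeta\|_{L^\infty}+\|D\zeta\|_{L^2}\le C$ by \cite[Theorem~8.16]{GT}. Hence $\int Dz:G=\int Dw:D\zeta\le C\delta$, that is,
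\begin{equation}\label{eq:L1}
 \|Dz\|_{L^1(B_1)}\le C\delta .
\end{equation}

Let $z_2$ be the projection of $z$, in the Dirichlet norm, onto the closed convex set $\{\zeta\in W^{1,2}_0(B_1):|\zeta|\le1\}$, and let $z_1:=z-z_2$. Then $\|Dz_2\|_{L^2}\le1$, and every $\zeta$ in this set satisfies
\[
 \int Dz_1:D\zeta\le\int Dz_1:Dz_2=\int Dw:Dz_2-\int|Dz_2|^2\le\delta-\int|Dz_2|^2 .
\]
Therefore $\|Dz_2\|_{L^2}^2\le\delta$, and $\Delta z_1$ is a measure of mass at most $\delta$ in $B_1$. By \eqref{eq:L1}, also $\|z_1\|_{W^{1,1}}\le C\delta^{1/2}$.

Let $\chi\in C_c^\infty(B_{3/4})$ equal $1$ on $B_{1/2}$, and set $W:=\chi z_1$. Then
\[
 \|DW\|_{L^2}\le C,\qquad|\Delta W|(\R^n)\le C\delta^{1/2},\qquad\|W\|_{\rm BMO}\le C .
\]
To check the last bound, write $W=\chi w-\chi H-\chi z_2$ and note that the last two terms are bounded. On the balls in \eqref{eq:morrey}, $w$ has bounded mean oscillation, so its mean is at most $C\log(2/\rho)$. The mean oscillation of $\chi w$ there is thus at most $C+C\rho\log(2/\rho)$. On balls of radius at least $1/8$, the $L^1$ bound for $w$ suffices.

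Proposition~\ref{prop:area} now gives $\int J(DW)\le C\delta^{1/4}$. On $B_{1/2}$ we have $Dw=DW+G'$ with $G':=DH+Dz_2$, so $J(Dw)\le J(DW)+C|G'|(|Dw|+|G'|)$. Since $|DH|\le C$ there, \eqref{eq:morrey} and \eqref{eq:L1} yield, for $\rho<1/2$,
\[
 \int_{B_\rho}J(Dw)\le C(\delta^{1/4}+\rho^{n-1}),\qquad\int_{B_\rho}|Dw|\le C(\rho^n+\delta).
\]
By Proposition~\ref{prop:reverse},
\[
 \Theta_w\Bigl(0,\frac\rho{3\sqrt n}\Bigr)\le C\Bigl[\eps+\rho+\rho^{2-n}\delta^{1/4}+\eps^{-n-1}(\rho+\rho^{1-n}\delta)^2\Bigr].
\]
Choosing $\eps$, then $\rho$, then $\delta$ small proves \eqref{eq:half} with $\lambda:=\rho/(6\sqrt n)$.

\medskip\noindent\emph{Step 3: the dichotomy.}
If $\|\Delta u\|_*\le\delta E^{1/2}$, then \eqref{eq:loj} follows from \eqref{eq:half}, because $\gamma\le1$ and $\Theta(0,2)\le1$. Otherwise \eqref{eq:weak} gives
\[
 E_{\rm rad}^{1/2}+E\ge cE^{1/(2\gamma)}.
\]
As $\gamma>1/2$, the term $E$ is absorbed when $\eps_1$ is small. Thus $E_{\rm rad}\ge cE^{1/\gamma}$, and \eqref{eq:loj} follows from \eqref{eq:mono}.
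\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set $\eps_0:=2^{2-n}\eps_1$. In the situation of (i), $\Theta(a,r)\le\eps_1$ for every $a\in B_r(x_0)$. Fix such an $a$ and $0<s\le r$, and put $\Theta_j:=\Theta(a,\lambda^js)$. If some $\Theta_j$ vanishes, then $u$ is constant near $a$ and the remaining steps of the iterations below are trivial.

For $\gamma=1$, \eqref{eq:loj} gives $\Theta_j\le(1-c)^j$. For $\gamma<1$, it shows that $\Theta_j^{1-1/\gamma}$ increases by at least $c(1/\gamma-1)$ at each step, so $\Theta_j\le Cj^{-\gamma/(1-\gamma)}$. Taking $s=r$, we find, for $\rho\le r/2$ and some $\alpha>0$,
\begin{equation}\label{eq:decay}
 \Theta(a,\rho)\le\begin{cases}C\bigl(\log(r/\rho)\bigr)^{-\gamma/(1-\gamma)},&\beta<1,\\ C(\rho/r)^{2\alpha},&\beta=1.\end{cases}
\end{equation}

Let $\bar u(\rho)$ be the mean of $u$ on $\partial B_\rho(a)$, and let $q:=1-1/(2\gamma)\in(0,1/2]$. For $\lambda^{j+1}s\le\rho\le\lambda^js$, we use \eqref{eq:mono}, then \eqref{eq:loj}, then concavity, to get
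\[
 |\bar u(\rho)-\bar u(\lambda^js)|\le C(\Theta_j-\Theta_{j+1})^{1/2}
 \le C\frac{\Theta_j-\Theta_{j+1}}{\Theta_j^{1/(2\gamma)}}\le C(\Theta_j^q-\Theta_{j+1}^q).
\]
The right side telescopes. Hence $\bar u(\rho)$ has a limit $u^*(a)$ as $\rho\downarrow0$, and $|u^*(a)-u_{B_s(a)}|\le C\Theta(a,s)^q$. In particular $u^*=u$ almost everywhere. If $s=|x-y|\le r/4$, Poincar\'e's inequality on $B_{2s}(x)\supset B_s(y)$ gives
\[
 |u^*(x)-u^*(y)|\le C\bigl(\Theta(x,2s)^q+\Theta(y,s)^q\bigr).
\]
Since $q\gamma/(1-\gamma)=\kappa$ for $\beta<1$, part (i) follows from \eqref{eq:decay}.

For (ii), fix $a\in\Omega$. By \eqref{eq:mono} and Proposition~\ref{prop:geometry}, every sequence of rescalings $u(a+r_j\,\cdot)$, $r_j\downarrow0$, has a subsequence that converges strongly in $W^{1,2}_{\rm loc}(\R^n)$. The limit is a $0$-homogeneous local minimizing constraint map with density $\Theta(a,0+)$ at the origin. If $a\in\Reg_0(u)$, this tangent map is constant, so $\Theta(a,0+)=0$. Together with (i), this gives
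\[
 \Sigma(u)=\{a:\Theta(a,0+)>0\}=\{a:\Theta(a,0+)\ge\eps_0\},
\]
and this set is relatively closed.

The dimension reduction of \cite{SU}, as presented in \cite[Sections~3.1--3.4]{Simon}, uses only this characterization, \eqref{eq:mono}, and strong compactness. It bounds $\dim\Sigma(u)$ by the largest dimension of a subspace along which a nonconstant tangent map is invariant. That dimension is at most $n-3$, since a nonconstant $0$-homogeneous map of two variables is not in $W^{1,2}_{\rm loc}$. In particular $\Sigma(u)=\emptyset$ if $n=2$. If $n=3$, an accumulation point of $\Sigma(u)$ would produce a tangent map with a singular ray, contrary to the dimension bound for that map.
\end{proof}

\section{Sharpness of the exponent \texorpdfstring{$2/3$}{2/3}}\label{sec:sharp}

In both examples the map wraps around a thin tube and drifts along it as the scale decreases. A drift of this kind also occurs in White's example of nonunique tangent maps \cite{White}. We first construct the map, and then build an obstacle around its image.

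Let $2/3\le\beta<1$, let $\eta>0$ be small, and define $\theta_0$ by $e^{-\theta_0/4}=\eta$. To keep an unbounded drift inside a bounded set, we use the unit-speed curve
\[
 c(\theta):=\bigl(e^{-\theta/4},e^{iA(\theta)}\bigr)\in\R\times\CC,\qquad
 A'(\theta)=\bigl(1-\tfrac1{16}e^{-\theta/2}\bigr)^{1/2},\qquad\theta\ge\theta_0 .
\]
Given a set $\cZ\subset\{p\in\R^k:|p|\le3/2\}\times[\theta_0,\infty)$, let $Z\subset\R^{k+1}\times\mathbb S^1$ be the closure of $\{(p,c(\theta)):(p,\theta)\in\cZ\}$. Then $Z\subset B_2$. Define a closed subset of $\R^{k+1}\times\CC$ by
\begin{equation}\label{eq:target}
 \begin{aligned}
 \oM(\cZ)&:=\{(q+\xi,we^{\rho+i\tau}):(q,w)\in Z,\ (\xi,\rho,\tau)\in S\}\cup\{|y|\ge3\},\\
 S&:=\{(\xi,\rho,\tau):\rho\ge0,\ \eta\rho\le\tau\le2\eta\rho,\ |\xi|\le\eta\rho^{1/\beta}\}.
 \end{aligned}
\end{equation}

\begin{proposition}\label{prop:obstacle}
\begin{enumerate}[label=\textup{(\roman*)}]
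\item There is an obstacle $K\subset\R^{k+3}$ with $C^{0,\beta}$ boundary such that $\oM(\cZ)=\R^{k+3}\setminus\operatorname{int}K$.
\item Let $(p,\theta)\in\cZ$, $y_0:=(p,c(\theta))$, and $F:=(F_0,-\mu c'(\theta)+\nu c''(\theta))$, where $\mu,\nu\ge0$ and
\begin{equation}\label{eq:force}
 |F_0|\le C_0\mu^\gamma,\qquad|F_0|+\mu+\nu\le C_0e^{-\theta/2}.
\end{equation}
Assume that, for some $\Lambda\in[1/16,1]$ and all $(p_1,\theta_1)\in\cZ$,
\begin{equation}\label{eq:support}
 F_0\cdot(p_1-p)-\mu(\theta_1-\theta)\le\Lambda\bigl(|p_1-p|^2+|\theta_1-\theta|^2\bigr).
\end{equation}
If $\eta\le\eta_0(\beta,C_0)$, then, with $C=C(\beta,C_0)$,
\[
 F\cdot(y-y_0)\le(\Lambda+C\eta)|y-y_0|^2\qquad\text{for all }y\in\oM(\cZ).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the obstacle.}
Write $\oM=\oM(\cZ)$, and let $O$ be its complement. It is bounded and open, and it contains the convex set $B_3\cap\{|w|<1\}$. The set $S$ is closed under addition. Hence, if $(q,w)\in O$, the path $(q,we^{-s(1+i\eta)})$, $s\ge0$, stays in $O$. This shows that $O$ is connected.

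Let $y_*=(q_*,w_*)\in\partial O$. If $|w_*|<1$, then $O$ coincides with $B_3$ near $y_*$. Otherwise put $e:=(0,w_*(1+\frac32i\eta))$. Let $y=(q,w)$ be near $y_*$, let $t>0$ be small, and let $|\xi|\le\frac\eta4t^{1/\beta}$. The last component of $y+te+\xi$ is $we^{\rho+i\tau}$, where $(\rho+i\tau)/t$ is as close to $1+\frac32i\eta$ as we wish. So this displacement is given by an element of $S$. It also increases $|y|$. Therefore
\[
 y\in\oM\quad\Longrightarrow\quad y+te+\xi\in\oM .
\]
In particular, for small $t_1>0$, the point $y_*+t_1e$ is interior to $\oM$, while $y_*-t_1e\in O$. Each nearby segment parallel to $e$ thus meets $\oM$ in a proper closed upper subinterval. By the displayed implication, its lower endpoint is a $C^{0,\beta}$ function on $e^\perp$. This is \eqref{eq:graph}, and (i) holds with $K:=\overline O$.

\medskip\noindent\emph{Step 2: the support inequality.}
Put $d:=|y-y_0|$. Since $|F|\le Ce^{-\theta/2}$ and $\Lambda\ge1/16$, we may assume that $d\le Ce^{-\theta/2}\le C\eta^2$. Then $|y|<3$. By density we may take $y=(q_1+\xi,w_1e^{\rho+i\tau})$, where $(\xi,\rho,\tau)\in S$ and $y_1:=(q_1,w_1)=(p_1,c(\theta_1))$ with $(p_1,\theta_1)\in\cZ$.

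We have $\rho\le e^\rho-1\le d$. Since $w\mapsto w/|w|$ is $1$-Lipschitz on $\{|w|\ge1\}$, we also have $|y_1-y_0|\le(1+3\eta)d$. The first coordinate of $c$ then shows that $|\theta_1-\theta|\le C\eta$, and therefore $|\theta_1-\theta|\le(1+C\eta)|c(\theta_1)-c(\theta)|$. Taylor's formula, $c'\cdot c''=0$, and \eqref{eq:support} give
\[
 F\cdot(y_1-y_0)\le F_0\cdot(p_1-p)-\mu(\theta_1-\theta)+C\eta|\theta_1-\theta|^2\le(\Lambda+C\eta)d^2 .
\]

It remains to bound $F\cdot(y-y_1)$. Write $F=(F^q,F^w)$ and $y_0=(q_0,w_0)$, so that $F^w=w_0(-i\mu A'+i\nu A''-\nu A'^2)$. Since $w_1(e^{\rho+i\tau}-1)=w_0(\rho+i\tau)+O(d^2)$, the $w$-component contributes at most
\[
 -\tau\mu A'+\tau\nu A''-\rho\nu A'^2+C\eta d^2\le-\tfrac12\eta\rho(\mu+\nu)+C\eta d^2 .
\]
By \eqref{eq:force}, $|F^q|\le C(\mu+\nu)^\gamma$. As $1/\beta=\gamma+2(1-\gamma)$, Young's inequality gives
\[
 F^q\cdot\xi\le C\eta\bigl(\rho(\mu+\nu)\bigr)^\gamma(\rho^2)^{1-\gamma}\le\tfrac12\eta\rho(\mu+\nu)+C\eta d^2 .
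\]
Adding the last three displays proves (ii).
\end{proof}

Two reductions will be used in both examples. Projection onto $\overline B_3$ preserves $\oM(\cZ)$ and does not increase energy, so it suffices to consider bounded competitors. Also, a global minimizer on the unit ball of $\R^{n_0}$, regarded as a function of $n>n_0$ variables, is a global minimizer on the unit ball of $\R^n$. To see this, extend a competitor by $u$ and compare energies on each $n_0$-dimensional slice.

The next proof uses a weighted form of the null Lagrangian with which Lin \cite{Lin} proved the minimality of $x/|x|$.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
It suffices to treat $n=3$.

\medskip\noindent\emph{Step 1: the profile.}
For $t\le t_1$, with $t_1<0$ and $|t_1|$ large, define
\[
 \Phi:=|t|^{-2\kappa-1},\qquad a:=\bigl(\Phi+\tfrac12\dot\Phi\bigr)^{1/2},\qquad\dot\theta:=-\bigl(\dot\Phi-\dot a^2\bigr)^{1/2}.
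\]
The quotient $\dot a^2/\dot\Phi$ is a positive rational function of $t$ of size $O(1/|t|)$, so it is increasing for $t\le t_1$. Hence $\theta$ is well defined up to a constant, and $a$ is a convex function of $\theta$. Moreover,
\[
 a=|t|^{-\kappa-1/2}\bigl(1+O(1/|t|)\bigr),\qquad-\dot\theta=\sqrt{2\kappa+1}\,|t|^{-\kappa-1}\bigl(1+O(1/|t|)\bigr),
\]
and each further derivative gains a factor $O(1/|t|)$. If $\kappa=0$, normalize $\theta$ by $\theta-\log|t|\to0$ as $t\to-\infty$. If $\kappa>0$, normalize it by $\theta(-\infty)=\theta_0+1$. In both cases $\theta\ge\theta_0$ when $|t_1|$ is large.

The curve $\Gamma:=(a,c(\theta))$ in $\R^4$ satisfies $|\dot\Gamma|^2=\dot\Phi$. Let $e_1$ be the first coordinate vector. Then
\[
 F:=\ddot\Gamma+\dot\Gamma-2ae_1
\]
is orthogonal to $\dot\Gamma$, by the definition of $a$. It has the form required in Proposition~\ref{prop:obstacle}, with
\[
 F_0=\ddot a+\dot a-2a<0,\qquad\mu=-\dot\theta-\ddot\theta>0,\qquad\nu=\dot\theta^2 .
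\]
Because $\gamma(\kappa+1)=\kappa+1/2$, the bounds \eqref{eq:force} hold with $C_0=C_0(\beta)$ once $|t_1|$ is large in terms of $\eta$. For $\widehat\cZ:=\{(a(t),\theta(t)):t\le t_1\}$, the left side of \eqref{eq:support} is nonpositive. Indeed, by orthogonality it is $F_0$ times the height of the convex graph of $a$ above its tangent line. Fixing $\eta$ small, we obtain
\begin{equation}\label{eq:eighth}
 F(t)\cdot(y-\Gamma(t))\le\tfrac18|y-\Gamma(t)|^2\qquad\bigl(y\in\oM(\widehat\cZ),\ t\le t_1\bigr).
\end{equation}

Let $\cZ:=\{(a(t)\omega,\theta(t)):\omega\in\mathbb S^2,\ t\le t_1\}$ and $\oM:=\oM(\cZ)\subset\R^6$, and set
\[
 u(x):=\Bigl(a(t)\frac x{|x|},\,c(\theta(t))\Bigr),\qquad t=t_1+\log|x| .
\]
Since $|\dot\Gamma|^2+2a^2=2(\Phi+\dot\Phi)$, we have $\Theta(0,r)=8\pi\Phi(t_1+\log r)\to0$. If $\kappa=0$, then $\theta\to\infty$ as $x\to0$, and $u$ has oscillation at least $2$ on every $B_r$. If $\kappa>0$, then $\theta(-\infty)-\theta(t)$ is comparable to $|t|^{-\kappa}$. This gives the asserted lower bound in both cases.

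\medskip\noindent\emph{Step 2: the weight.}
For $y\in\R^4$ write $Y:=y-\Gamma(t)$, and define
\[
 \varphi_t(y):=\Phi(t)+\dot\Gamma(t)\cdot Y-\tfrac14|Y|^2,\qquad\varphi:=\Bigl(\sup_{t\le t_1}\varphi_t\Bigr)_+ .
\]
The function $\varphi$ is locally Lipschitz. Suppose that $y\in\oM(\widehat\cZ)$ and $\varphi(y)>0$. Since $\varphi_t\le\Phi+\dot\Phi\to0$ as $t\to-\infty$, the supremum is attained at some $t\le t_1$. There $0\le\partial_t\varphi_t(y)=(\ddot\Gamma+\frac12\dot\Gamma)\cdot Y$. With \eqref{eq:eighth}, this gives
\begin{equation}\label{eq:HJ}
 \begin{aligned}
 \varphi_t+\tfrac12|\nabla\varphi_t|^2&=a^2+\tfrac12\dot\Gamma\cdot Y-\tfrac18|Y|^2\\
 &\le a^2+2a\,e_1\cdot Y+F\cdot Y-\tfrac18|Y|^2\le(e_1\cdot y)^2 .
 \end{aligned}
\end{equation}

\medskip\noindent\emph{Step 3: minimality.}
Let $v=(z,v')$, with $z,v'\in\R^3$, be a bounded competitor. By \eqref{eq:target}, $\hat v:=(|z|,v')$ takes values in $\oM(\widehat\cZ)$. Put $g:=\varphi\circ\hat v$. Consider a point where $g>0$ and where $g$ and $\hat v$ are approximately differentiable, and let $t$ be a maximizing parameter there. The nonnegative function $g-\varphi_t\circ\hat v$ vanishes at this point, so $Dg=\nabla\varphi_t(\hat v)D\hat v$. By \eqref{eq:HJ},
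\[
 0\le g\le|z|^2,\qquad|Dg|^2\le2(|z|^2-g)|D\hat v|^2\qquad\text{a.e.}
\]

For bounded $W^{1,2}$ maps $h:B_1\to\R$ and $\omega:B_1\to\R^3$, put
\[
 \mathcal L(h,\omega):=h\bigl((\dv\omega)^2-\tr(D\omega)^2\bigr)+Dh\cdot T,\qquad T:=\omega\dv\omega-(D\omega)\omega .
\]
For smooth maps, $\mathcal L=\dv(hT)$ is a null Lagrangian. By approximation, $\int_{B_1}\mathcal L$ depends only on the traces of $h$ and $\omega$. If these are a constant $h_0$ and the identity, evaluation at $(h_0,x)$ shows that the integral is $8\pi h_0$. Almost everywhere on $\{|\omega|=1\}$ we have
\[
 (\dv\omega)^2-\tr(D\omega)^2\le|D\omega|^2,\qquad|T|^2\le2|D\omega|^2,
\]
as one checks in coordinates in which $\omega=(0,0,1)$ and the last row of $D\omega$ vanishes.

Take $h:=(g-\delta)_+$ and $\omega:=z/\max\{|z|,\sqrt\delta\}$, with $\delta>0$ small. On $\{g>\delta\}$ we have $\omega=z/|z|$, and
\[
 \mathcal L\le g|D\omega|^2+2(|z|^2-g)^{1/2}|D\omega||D\hat v|\le|z|^2|D\omega|^2+|D\hat v|^2=|Dv|^2 .
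\]
Elsewhere $\mathcal L=0$ almost everywhere. Letting $\delta\downarrow0$, we conclude that
\[
 \int_{B_1}|Dv|^2\ge8\pi\varphi(\Gamma(t_1))\ge8\pi\Phi(t_1)=\int_{B_1}|Du|^2 .\qedhere
\]
\end{proof}

\section{A nowhere continuous minimizer}\label{sec:nowhere}

We now insert thin tubes at a dense set of points. Minimality will follow from Hardy's inequality, as for the equator map of J\"ager--Kaul \cite{JK} and the radial constraint map in \cite[Proposition~3.1]{Survey}. This is the source of the restriction $n\ge7$.

Let $B$ be the unit ball of $\R^7$. For $V\ge0$, put
\[
 [V]:=\sup\Bigl\{\int_BV\varphi^2:\varphi\in W^{1,2}_0(B),\ \int_B|D\varphi|^2\le1\Bigr\}.
\]
The Hardy and Sobolev inequalities give $[6|x-x_0|^{-2}]\le\frac{24}{25}$ and $[V]\le C\|V\|_{L^{7/2}}$.

Let $e:=(0,1)\in\R^{14}\times\R$. Consider a map $P=(U,\theta)\in C^{1,1}(\overline B;\R^{14}\times(0,\infty))$ that is smooth off finitely many spheres and has $DU$ injective on $\overline B$. Let $V$ be a measurable function, bounded above and below by positive constants, and set $f:=DP^{\mathsf T}\Delta P$. We call $(P,V)$ a \emph{calibrated pair} if, at almost every $x\in B$,
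\begin{gather}
 \Delta P(x)\cdot Y-f(x)\cdot(x'-x)\le\tfrac12V(x)\bigl(|Y|^2+|x'-x|^2\bigr),\label{eq:A}\\
 |\Delta P|^2+|f|^2\le-3V\Delta\theta,\label{eq:B}\\
 |\Delta P|+|f|+|D\theta|^2\le e^{-\theta}V,\label{eq:C}
\end{gather}
where \eqref{eq:A} is required for all $x'\in B$ and $s\ge0$, with $Y:=P(x')+se-P(x)$. The parameter $s$ reserves room for later tubes. The error $f$ will be kept small and removed at the end.

\begin{proposition}\label{prop:insert}
Let $(P,V)$ be a calibrated pair, let $P$ be smooth near $x_0\in B$, and let $\delta>0$. There is a calibrated pair $(\tilde P,\tilde V)$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item We have $\tilde V\ge V$, $[\tilde V]\le\max\{[V],\frac{24}{25}\}+\delta$, $\tilde\theta\ge\theta-\delta$, and
\[
 \|\tilde P-P\|_{W^{1,2}}+\|\Delta\tilde P-\Delta P\|_{L^1}+\|\tilde U-U\|_{L^\infty}+\|\tilde f-f\|_{L^{14}}\le\delta .
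\]
\item There is a point $x_1\in B\cap B_\delta(x_0)$ near which $\tilde P$ is smooth and at which $D\tilde\theta(x_1)=0$. If $D\theta(x_0)=0$, then also $\tilde\theta(x_1)\ge\theta(x_0)+1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Translate coordinates so that $x_0=0$; all balls $B_r$ below are centered there. We modify the pair twice, each time with errors in (i) as small as we wish. Let $\delta'>0$ be small.

\medskip\noindent\emph{Step 1: stability away from the point.}
Fix $R$ with $B_{2R}\subset B$. Suppose that $\tilde P=P+q+\sigma e$, where $\sigma\ge0$ vanishes outside $B_{R/2}$ and $q$ is harmonic outside $\overline B_{R/2}$. We claim that $(\tilde P,(1+\delta')V)$ satisfies \eqref{eq:A}--\eqref{eq:C} for almost every $x\notin B_R$, provided that
\[
 \|q\|:=\|q\|_{L^\infty(B)}+\|q\|_{C^2(B\setminus\overline B_{R/2})}
\]
is small enough. For $x\notin B_R$, distinguish the cases $|x'-x|<R/2$ and $|x'-x|\ge R/2$. In both,
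\[
 |q(x')-q(x)|\le C_R\|q\||x'-x|,\quad|q(x')-q(x)-Dq(x)(x'-x)|\le C_R\|q\||x'-x|^2 .
\]
At $x$ we have $\Delta\tilde P=\Delta P$, $\tilde f=f+Dq^{\mathsf T}\Delta P$, and $|\Delta P|\le V$. Thus \eqref{eq:A} for $\tilde P$ follows from \eqref{eq:A} for $P$, used with $s+\sigma(x')$ in place of $s$. Inequalities \eqref{eq:B} and \eqref{eq:C} follow from $|\tilde f-f|\le C\|q\||\Delta P|$ and the positive lower bound for $e^{-\theta}V$.

\medskip\noindent\emph{Step 2: flattening.}
Let $L$ be the first-order Taylor polynomial of $P$ at $0$, and let $\chi\in C_c^\infty(B_2)$ equal $1$ on $B_1$. Let $\psi$ be smooth and radial, with $\psi=0$ on $B_{1/2}$, $\Delta\psi\le0$ everywhere, $\Delta\psi=-1$ on $B_2\setminus B_1$, and $\Delta\psi=0$ outside $B_3$. For small $\rho$, set
\[
 P^\flat:=P-\chi(x/\rho)(P-L)+C_1\rho^2\psi(x/\rho)\,e .
\]
Choose $C_1$, independent of $\rho$, so that $\Delta\theta^\flat\le-1$ on $B_{2\rho}\setminus B_\rho$. The maps $P^\flat$ are bounded in $C^{1,1}$ and equal $L$ on $B_{\rho/2}$. As $\rho\downarrow0$, they converge to $P$ in $C^1\cap W^{2,14}$.

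We have $|\Delta P^\flat|^2\le-C\Delta\theta^\flat$, uniformly in $\rho$. On $B_\rho$ this holds because $\Delta P^\flat$ is a bounded nonpositive multiple of $e$. On $B_{2\rho}\setminus B_\rho$ it follows from the choice of $C_1$, and outside $B_{2\rho}$ from \eqref{eq:B}. The left side of \eqref{eq:A} for $P^\flat$ equals
\[
 \Delta P^\flat(x)\cdot\bigl(P^\flat(x')-P^\flat(x)-DP^\flat(x)(x'-x)\bigr)+s\Delta\theta^\flat(x)\le C|x'-x|^2 .
\]
Hence $P^\flat$ satisfies \eqref{eq:A}--\eqref{eq:C} with $V$ replaced by a constant $C_2$ independent of $\rho$.

Choose $R$ with $[C_2\mathbf 1_{B_R}]\le\delta'$. By Step~1, $(P^\flat,(1+\delta')V+C_2\mathbf 1_{B_R})$ is calibrated for small $\rho$. The value and the gradient at $0$ are unchanged. We may therefore assume from now on that $P$ is affine near $0$.

\medskip\noindent\emph{Step 3: a harmonic map into a thin paraboloid.}
Parametrize the meridian of $\{(z,b)\in\R^7\times\R:|z|^2+2b=0\}$ by arclength $s$, so that $|z|=a(s)$ with $a(0)=0$ and $a'=(1+a^2)^{-1/2}$. A map $Q_0=(a(s)x/|x|,-a(s)^2/2)$, with $s=s(t)$ and $t=\log|x|$, is harmonic into this paraboloid when
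\[
 \ddot s+5\dot s=6a(s)a'(s).
\]
The rest point $s=0$ has eigenvalues $1$ and $-6$. Take the solution with $s\sim\dot s\sim e^t$ as $t\to-\infty$. The function $aa'$ is increasing and lies in $(0,1)$ for $s>0$. Integrating $(e^{5t}\dot s)^{\textstyle\cdot}=6e^{5t}aa'$, we find that the solution is global, that $0<\dot s<2$, and that $s\to\infty$. Applying $\Delta$ to the constraint gives, for $Q_0=(z_0,b_0)$,
\[
 -\Delta Q_0=W_0\,(z_0,1),\qquad W_0=\frac{|Dz_0|^2}{1+|z_0|^2}\le\frac{4+6a^2}{(1+a^2)|x|^2}\le\frac6{|x|^2}.
\]
The map $Q_0$ is Lipschitz near $0$, so this equation holds across $0$ and $Q_0$ is smooth. Also, $Dz_0$ is invertible everywhere.

Given $0<\eps\le\ell\le1$ and $r>0$, define $Q=(z,b):=\eps Q_0(\Lambda x)+(0,\ell)$ on $B_r$, where $\Lambda>0$ is chosen so that $b=0$ on $\partial B_r$. Extend $Q$ harmonically by $z=(c_1+c_2|x|^{-7})x$ and $b=c_3(|x|^{-5}-r^{-5})$, matching values and first derivatives. Then $Q\in C^{1,1}_{\rm loc}(\R^7)$, $b\le b(0)=\ell$, and $b<0$ outside $\overline B_r$. Moreover,
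\begin{equation}\label{eq:model}
 -\Delta Q=W\,(z,\eps),\qquad0\le W\le6|x|^{-2}\mathbf 1_{B_r},\qquad W\in L^\infty,\qquad|Db|\le2\eps/|x|,
\end{equation}
and
\begin{equation}\label{eq:parab}
 |z|^2+2\eps(b-\ell)\ge0\ \text{ on }\R^7,\quad\text{with equality on }B_r .
\end{equation}
Indeed, outside $B_r$ the function in \eqref{eq:parab} is radial and subharmonic, with zero Cauchy data on $\partial B_r$.

On $B_r$ we have $|z|^2+\eps^2\le3\eps\ell$, and so $|Dz|^2\le18\eps|x|^{-2}$. For fixed $\ell$ and $r$, as $\eps\downarrow0$, it follows that $Q\to0$ in $W^{1,2}(B)$ and in $C^2(B\setminus\overline B_r)$, that $z\to0$ uniformly on $B$, and that $\Delta Q\to0$ in $L^1$.

\medskip\noindent\emph{Step 4: the Hardy constant.}
For bounded $V$,
\begin{equation}\label{eq:hardy}
 \limsup_{R\downarrow0}\bigl[V+6|x|^{-2}\mathbf 1_{B_R}\bigr]\le\max\{[V],\tfrac{24}{25}\}.
\end{equation}
To see this, take almost maximizing functions $\varphi_R$ with $\varphi_R\rightharpoonup\varphi$ along a subsequence. Then $\int V\varphi_R^2\to\int V\varphi^2\le[V]\|D\varphi\|_{L^2}^2$. Also $\int_{B_R}|x|^{-2}\varphi^2\to0$. Hardy's inequality for $\varphi_R-\varphi$ therefore bounds the upper limit of the singular term by $\frac{24}{25}(1-\|D\varphi\|_{L^2}^2)$.

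\medskip\noindent\emph{Step 5: insertion.}
Let $\iota$ be a linear isometry of $\R^7$ onto the orthogonal complement of the range of $DU(0)$ in $\R^{14}\times\{0\}$. Since $DU(0)$ is injective, $e$ is not in the range of $DP(0)$. Let $e'$ be the normalized component of $e$ orthogonal to that range, and put $\tau:=e\cdot e'\in(0,1]$. The range of $\iota$ is orthogonal to $e$, to $e'$, and to the range of $DP(0)$. Define
\[
 \tilde P:=P+\iota z+be',\qquad\tilde V:=(1+\delta')V+\min\{N,6|x|^{-2}\}\mathbf 1_{B_R}.
\]
Then $\tilde P=P+q+b_+e$, where $\|q\|\le\ell|e'-e|+o(1)$ as $\eps\downarrow0$, provided that $r<R/2$. We choose the parameters in the following order.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Take $R<\delta$ so small that $P$ is affine on $B_{2R}\subset B$, that \eqref{eq:hardy}, applied to $(1+\delta')V$, gives the required bound for $[\tilde V]$, and that $2|D\theta(0)|^2e^{1+\sup\theta}\le3R^{-2}$.
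\item If $D\theta(0)=0$, then $e'=e$ and $\tau=1$, and we take $\ell=1$. Otherwise take $\ell\le\tau$ so small that $\ell|e'-e|$ is small enough for Step~1 and for (i).
\item Take $r<R/2$ with $r|D\theta(0)|<\tau\ell$. Then take $\eps$ small, and finally $N\ge\sup W$ large.
\end{enumerate}

Step~1 gives \eqref{eq:A}--\eqref{eq:C} outside $B_R$. On $B_R$ we have $\Delta\tilde P=-W(\iota z+\eps e')$. Differentiating the equality in \eqref{eq:parab} shows that $\tilde f=0=f$ there. So \eqref{eq:A} and \eqref{eq:B} are trivial on $B_R\setminus B_r$.

Let $x\in B_r$ and $Y=\tilde P(x')+se-\tilde P(x)$. If $x'\in B_{2R}$, write $z',b'$ for the values of $z,b$ at $x'$. Orthogonality and \eqref{eq:parab} give
\[
 \Delta\tilde P\cdot Y=-W\bigl(z\cdot(z'-z)+\eps(b'-b+\tau s)\bigr)\le\tfrac12W|z'-z|^2\le\tfrac12W|Y|^2 .
\]
If $x'\notin B_{2R}$ and $2\sqrt\eps\le R$, then $\Delta\tilde P\cdot Y\le2\sqrt\eps\,W|Y|\le W|x'-x||Y|$. This proves \eqref{eq:A}. Next,
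\[
 |\Delta\tilde P|^2\le3\eps\ell W^2\le3\eps\tau W^2=-3W\Delta\tilde\theta,
\]
which gives \eqref{eq:B}. By (a) and \eqref{eq:model}, for small $\eps$ we have on $B_R$
\[
 |\Delta\tilde P|+|D\tilde\theta|^2\le(12\sqrt\eps+8\eps^2)|x|^{-2}+2|D\theta(0)|^2\le6e^{-\tilde\theta}|x|^{-2}.
\]
The left side is bounded, so \eqref{eq:C} holds for large $N$. Finally, $D\tilde U$ is injective on $\overline B_r$ because $Dz$ is, and elsewhere because it is close to $DU$. Thus $(\tilde P,\tilde V)$ is calibrated, and (i) follows from the limits in Step~3.

By (c), $\tilde\theta(0)=\theta(0)+\tau\ell$ exceeds the maximum of $\tilde\theta$ on $\partial B_r$. A maximum point $x_1$ of $\tilde\theta$ on $\overline B_r$ is therefore interior, and it satisfies (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nowhere}]
It suffices to treat $n=7$. Let $\beta=2/3$, so that $\gamma=1/2$, and let $\eta$ and $\theta_0$ be as in Section~\ref{sec:sharp}. The constants $C$ below do not depend on $\eta$.

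\medskip\noindent\emph{Step 1: the limit pair.}
Start from the calibrated pair $P_0(x):=(x,0,\theta_0+1)$, with $V_0$ a positive constant such that $[V_0]\le\frac{24}{25}$. Let $(O_j)$ be a sequence of balls in $B$ that contains each member of a countable base infinitely often.

At stage $j$, apply Proposition~\ref{prop:insert} at a point of $O_j$ near which the current map is smooth. This produces a critical point of $\theta$ in $O_j$. Each further application, at the latest critical point, raises the critical value by at least $1$. After finitely many applications we obtain a calibrated pair $(P_j,V_j)$ with $\theta_j>j+1$ on a nonempty open subset of $O_j$. We choose the numbers $\delta$ in all these applications to have sum at most $\eta$.

Then $P_j\to P=(U,\theta)$ in $W^{1,2}$, $\Delta P_j\to\Delta P$ in $L^1$, and $f_j$ converges in $L^{14}$ to a limit $f$. The increments are summable, so these convergences also hold almost everywhere. The functions $V_j$ increase to a function $V$, and
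\[
 [V]\le\tfrac{24}{25}+\eta,\qquad\|f\|_{L^{14}}\le\eta,\qquad|U|\le1+\eta,\qquad\theta\ge\theta_0 .
\]
Inequalities \eqref{eq:A}--\eqref{eq:C} hold for all $x,x'$ in a set $G\subset B$ of full measure. Since $\theta\ge\theta_j-\eta$, the function $\theta$ is essentially unbounded on every ball.

\medskip\noindent\emph{Step 2: removal of the error.}
For small $\eta$, the contraction principle in $W^{2,14}\cap W^{1,14}_0(B;\R^7)\subset C^1(\overline B)$ gives a solution of
\[
 \Delta\zeta=-(I+D\zeta)^{-\mathsf T}f,\qquad\|\zeta\|_{W^{2,14}}\le C\eta .
\]
Here we use the $W^{2,p}$ estimate for the Dirichlet problem \cite[Theorem~9.15 and Lemma~9.17]{GT}. The map $X:=x+\zeta$ satisfies
\[
 DX^{\mathsf T}\Delta X=-f,\qquad|\Delta X|\le2|f|,\qquad|X(x')-X(x)|\ge(1-C\eta)|x'-x| .
\]
Extend $\zeta$ to $\R^7$ with comparable norm, and let $\mathcal M$ be the Hardy--Littlewood maximal operator. Morrey's inequality with exponent $8$ gives
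\[
 |X(x')-X(x)-DX(x)(x'-x)|\le h(x)|x'-x|^2,\qquad h:=C(\mathcal M|D^2\zeta|^8)^{1/8},
\]
and $\|h\|_{L^{14}}\le C\eta$. Put $V':=V+4|f|h$, so that $[V']\le\frac{24}{25}+C\eta$. After removing a null set from $G$, we add \eqref{eq:A} with $s=0$ to the estimate for $X$. The terms linear in $f$ cancel. For $\Pi:=(X,U,\theta)$ and $x,x'\in G$, we obtain
\begin{equation}\label{eq:final}
 \Delta\Pi(x)\cdot\bigl(\Pi(x')-\Pi(x)\bigr)\le\bigl(\tfrac12+C\eta\bigr)V'(x)|\Pi(x')-\Pi(x)|^2 .
\end{equation}

\medskip\noindent\emph{Step 3: the obstacle and the minimizer.}
Let $\cZ:=\Pi(G)$ and $\oM:=\oM(\cZ)\subset\R^{24}$, and set
\[
 u:=(X,U,c(\theta))\in W^{1,2}\cap L^\infty(B;\oM).
\]
By the chain rule, $\Delta u=(\Delta X,\Delta U,c'(\theta)\Delta\theta+c''(\theta)|D\theta|^2)\in L^1$. For $x\in G$, apply Proposition~\ref{prop:obstacle} to $F:=\Delta u(x)/V'(x)$, with $\mu=-\Delta\theta/V'$ and $\nu=|D\theta|^2/V'$. Conditions \eqref{eq:force} follow from \eqref{eq:B} and \eqref{eq:C}, with an absolute constant $C_0$, and \eqref{eq:support} is \eqref{eq:final}. Hence
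\[
 2\Delta u(x)\cdot(y-u(x))\le(1+C\eta)V'(x)|y-u(x)|^2\qquad(y\in\oM).
\]
For a bounded competitor $v=u+\varphi$, it follows that
\[
 \int_B|Dv|^2-\int_B|Du|^2=\int_B|D\varphi|^2-2\int_B\Delta u\cdot\varphi
 \ge\Bigl(\frac1{25}-C\eta\Bigr)\int_B|D\varphi|^2 .
\]
Thus $u$ is a global minimizer when $\eta$ is small.

The essential range of the Sobolev function $\theta$ on any ball is an interval, and by Step~1 this interval is unbounded. The last component $e^{iA(\theta)}$ of $u$ therefore has the whole unit circle as its essential range. So $u$ has essential oscillation at least $2$ on every ball.
\end{proof}

\end{document}
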